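\documentclass[12pt]{amsart}
\usepackage{amsfonts, amssymb}

\def\CC{{\mathbb C}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\LL{{\mathbb L}}
\def\Aff{{\mathbb A}}
\def\pH{{}^p{\mathcal H}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\title[Hodge classes of complete intersections]{On Hodge classes of complete intersections in products of projective spaces and of their mirrors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the Hodge conjecture for very general complete intersections in products of projective spaces, with no restriction on dimension, codimension or multidegrees. In the Calabi-Yau case we also prove it for very general Batyrev-Borisov mirrors. The main difficulty comes from the summands of cohomology on which the hypergeometric flat connection has finite monodromy. We show that they are algebraic by combining a motivic form of the Ax-Katz congruence with the theory of critical covering problems.
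\end{abstract}

\maketitle

\section{Introduction}\label{intro}
Complete intersections in products of projective spaces were among the first Calabi-Yau manifolds to be studied systematically in string theory \cite{CDLS}. Their mirrors are given by the construction of Batyrev and Borisov \cite{BB}, which is governed by a pair of dual reflexive Gorenstein cones. Borisov \cite{Bor} attached to any such pair a bundle of stringy cohomology spaces with a flat connection. This bundle is a direct sum over the faces of the cone, and the connection on each summand comes from a GKZ hypergeometric system.

One of the questions left open in \cite{Bor} concerns the categories of boundary conditions that should accompany these spaces. A basic thing to know about such a category is which cohomology classes occur as charges of its objects. On the $B$ side the expected answer is the Hodge conjecture. For a very general member of a family it is a statement about the connection, namely that a rational flat section which stays in the middle of the Hodge filtration is the class of an algebraic cycle.

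For complete intersections in a single projective space this is classical. The primitive cohomology of a very general member of positive dimension has no Hodge classes, except for quadrics, intersections of two quadrics and cubic surfaces, see \cite{SGA7}. In those three cases the cycles are linear subspaces.

With several factors, the equations need not be ample, and every subsystem of equations can contribute to the cohomology. Even if the whole system is Calabi-Yau, a subsystem may have a strongly positive anticanonical class and contribute a summand which consists entirely of Hodge classes. Such summands have finite monodromy and correspond to algebraic hypergeometric functions \cite{AS}. They no longer form a short list. For example, one can place any number of quadrics and cubic surfaces over a finite degeneracy locus. Monodromy arguments cannot remove these classes, so one has to prove that they are algebraic.

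Let us fix notation. Let $P=\prod_{i\in I}\PP^{n_i}$. Let $D=(d_{ij})$, $i\in I$, $j\in J$, be a matrix of nonnegative integers with nonzero columns $d_j$. Let $H_j\subset P$ be a hypersurface of multidegree $d_j$, and put
$$
X=\bigcap_{j\in J}H_j,\qquad n=\sum_i n_i-|J|,\qquad e_i=n_i+1-\sum_j d_{ij}.
$$
Thus $e=(e_i)$ is the multidegree of $-K_X$. We write $|v|$ for the sum of the entries of a vector $v$. The Hodge conjecture is always understood with rational coefficients. Our main results are the following.

\medskip\noindent
{\bf Theorem \ref{main}.}
For any $(n_i)$ and $D$, and for very general $H_j$, all Hodge classes on $X$ are algebraic.

\medskip\noindent
{\bf Theorem \ref{mirror}.}
Suppose that $e=0$. Then all Hodge classes on a smooth toric compactification of a very general Batyrev-Borisov mirror of $X$ are algebraic.

\medskip
Theorem \ref{mirror} is much the easier of the two. The proof of Theorem \ref{main} is built around the covering number
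\begin{equation}\label{tau}
\tau(e)=\min\{|c|:\ c\in\ZZ_{\geq 0}^J,\ Dc\geq e\}.
\end{equation}
By differentiating periods we show that new Hodge classes can occur only if $\tau(e)\geq n/2$. We then pass to a minimal set of rows of $D$ with the same covering number. It splits into independent components. The decomposition theorem shows that each of them has dimension at most twice its own covering number. A theorem of Gallai then implies that the incidence graph of each component has first Betti number at most two. For such components we prove, for arbitrary coefficients, that the class of the complement of the hypersurfaces is divisible by the expected power of the Lefschetz motive. This divisibility forces the Hodge classes to be algebraic.

The closest earlier results known to us are those of Bruzzo and Grassi \cite{BG} and of Bruzzo and Montoya \cite{BM}. They treat very general ample hypersurfaces and complete intersections in toric varieties, under hypotheses which force the Hodge classes to come from the ambient space. Here the equations are only nef and the additional classes are allowed. We borrow several tools. The additive invariant which measures the failure of the Hodge conjecture follows an idea of Arapura and Kang \cite{AK}. Divisibility by the first power of the Lefschetz motive is obtained by the method of \cite{BEL,FR}, and our higher divisibility is modeled on the congruences of Ax and Katz \cite{Katz}. Lemma \ref{gallai} is due to Gallai, Stehl\'ik and Seb\H{o} \cite{Gal,Ste,Seb}. We do not prove the Hodge conjecture for the families attached to arbitrary reflexive Gorenstein cones.

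The paper is organized as follows. In Section \ref{flat} we give a criterion for the absence of flat Hodge classes. Section \ref{motivic} contains the divisibility results and Section \ref{covering} contains the combinatorics. These three sections are independent of each other. We prove Theorem \ref{main} in Section \ref{ci} and Theorem \ref{mirror} in Section \ref{mir}. Section \ref{last} lists some open questions.

\section{Flat Hodge classes and residues}\label{flat}
In this section $P$ is any smooth connected projective variety of dimension $N$. Let $H_j$, $j\in J$, and $B_k$ be smooth divisors which meet transversally, and put $H=\sum H_j$, $B=\sum B_k$. For $J'\subseteq J$ let $X_{J'}=\bigcap_{j\in J'}H_j$. We put $X=X_J$, $m=|J|$ and $n=N-m$. We make two assumptions.
\begin{itemize}
\item Some linear combination of the $H_j$ and $B_k$ is ample.
\item $H^q(P\setminus H,\Omega^p(\log B)(-B))=0$ for all $p$ and all $q>0$.
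\end{itemize}
Both hold if $H$ is ample and $B=0$.

\begin{definition}
Let $V^a\subseteq H^a(X,\QQ)$ be the common kernel of the Gysin maps to all $X_{J\setminus j}$ and the restriction maps to all $X\cap B_k$. We write $V=V^n$.
\end{definition}

\begin{lemma}\label{residue}
We have $V^a=0$ for $a>n$. Every element of $V$ is the iterated residue of a regular $N$-form on $P\setminus H$.
\end{lemma}

\begin{proof}
Consider the weight spectral sequence of $H^*(P\setminus H,B\setminus H)$, see \cite{Hodge}. Its first page consists of the cohomology of the intersections of the $H_j$ and $B_k$. The differential is made of Gysin maps which remove an $H_j$ and restriction maps which add a $B_k$. An element of $V^a$ is a cocycle, and the sequence degenerates at the second page. Hence this element is the residue of a class in $H^{a+m}(P\setminus H,B\setminus H)$. By the second assumption, the latter cohomology is computed by the global sections of $\Omega^\bullet(\log B)(-B)$ on $P\setminus H$. It therefore vanishes in degrees above $N$, and in degree $N$ it is spanned by regular $N$-forms.
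\end{proof}

\begin{lemma}\label{reduce}
A nonzero Hodge class in $V$ has nonzero self-intersection. If $V$ has no nonzero Hodge classes, and the Hodge conjecture holds for all $X_{J\setminus j}$ and $X\cap B_k$, then it holds for $X$.
\end{lemma}

\begin{proof}
The space $V$ is annihilated by the classes of all $H_j$ and $B_k$, so it is primitive. The Hodge-Riemann relations give the first claim, as well as $H^n(X,\QQ)=V\oplus V^\perp$.

By Poincar\'e duality, the orthogonal complement of $V^{2n-a}$ in $H^a(X,\QQ)$ is spanned by restrictions from the $X_{J\setminus j}$ and Gysin images from the $X\cap B_k$. Polarizable Hodge structures are semisimple, so the Hodge classes in this complement lift to Hodge classes and are algebraic. By Lemma \ref{residue} and the assumption on $V$, this accounts for all Hodge classes of degree at most $n$. The hard Lefschetz theorem takes care of the higher degrees.
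\end{proof}

Now let $H_j=\{f_j=0\}$ vary in the complete linear systems of fixed base point free line bundles $L_j$. For $c\in\ZZ_{\geq0}^J$ put
$$
S_c=H^0\Big(P,K_P\otimes\bigotimes_j L_j^{1+c_j}\Big).
$$
An element $R\in S_c$ gives a regular $N$-form $\omega_R=R/\prod_j f_j^{1+c_j}$ on $P\setminus H$.

\begin{proposition}\label{NL}
Suppose that there is $c$ with $|c|<n/2$ such that the multiplication map
$$
S_c\otimes\bigotimes_j{\rm Sym}^{c_j'-c_j}H^0(P,L_j)\to S_{c'}
$$
is surjective for all $c'\geq c$. Then for very general $(f_j)$ the space $V$ has no nonzero Hodge classes.
\end{proposition}

\begin{proof}
Let $n=2t$ and let $\alpha\in V$ be a Hodge class. Since $(f_j)$ is very general, the flat continuation of $\alpha$ stays of type $(t,t)$ in a neighborhood of $(f_j)$.

Let $R\in S_c$. The comparison of the pole order and Hodge filtrations \cite[II.3.13]{ED} shows that $[\omega_R]$ lies in $F^{N-|c|}$. Its residue then lies in $F^{n-|c|}\subseteq F^{t+1}$. Hence the period $\int_X\alpha\cup{\rm Res}\,\omega_R$ vanishes identically in the neighborhood.

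Up to a constant, this period is the integral of $\omega_R$ over a tube around a cycle dual to $\alpha$. The tube can be kept fixed as $(f_j)$ moves, so we may differentiate under the integral sign. The surjectivity assumption shows that the period vanishes for all $R\in S_{c'}$ and all $c'\geq c$. Every regular $N$-form on $P\setminus H$ is of this kind. Lemma \ref{residue} now gives $\int_X\alpha^2=0$, so $\alpha=0$ by Lemma \ref{reduce}.
\end{proof}

\section{Divisibility by the Lefschetz class}\label{motivic}
For a field $k$ of characteristic zero, let $R(k)$ be the subring generated by effective motives in the Grothendieck ring of Chow motives over $k$ with rational coefficients. Every $k$-variety $Z$ has a class $[Z]\in R(k)$. This class is additive for stratifications, is multiplicative, and equals the class of the motive of $Z$ if $Z$ is smooth and projective \cite{GS}. Put $\LL=[\Aff^1]$. We say that a class is \emph{divisible by $\LL^c$} if it lies in $\LL^cR(k)$. Note that $\LL-1$ is invertible modulo $\LL^c$.

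For a Chow motive $M$ over $\CC$, let $\delta_t(M)$ be the dimension of the space of Hodge classes in $H^{2t}(M)$ minus the dimension of its subspace of algebraic classes. This is additive for direct sums, so it defines a homomorphism $\delta_t:R(\CC)\to\ZZ$. We have $\delta_t(\LL\xi)=\delta_{t-1}(\xi)$. The Lefschetz theorem on $(1,1)$-classes gives $\delta_t=0$ for $t\leq1$. Therefore
\begin{equation}\label{delta}
\delta_t(\xi)=0\quad\hbox{if $t\geq 1$ and $\xi$ is divisible by $\LL^{t-1}$.}
\end{equation}

In the next two proofs we use the categories $DM_c(S)$ of constructible motives with rational coefficients. They admit the six operations and satisfy localization and continuity \cite{CD}. We call an object effective if it lies in the thick subcategory generated by the $p_!\QQ_Z$ for varieties $p:Z\to S$. Effectivity is preserved by pullback and by direct image with compact support. Over a field, $K_0(DM_c(k))$ is the Grothendieck group of Chow motives, the classes of effective objects form $R(k)$, and $p_!\QQ_Z$ has class $[Z]$, see \cite{Bon}.

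\begin{lemma}\label{fiber}
Let $\xi$ be an integer combination of varieties over a $k$-variety $S$. Suppose that its fiber over every scheme-theoretic point $s\in S$ is divisible by $\LL^c$ in $R(k(s))$. Then $[\xi]$ is divisible by $\LL^c$ in $R(k)$.
\end{lemma}

\begin{proof}
At a generic point of $S$, the class of $\xi$ is $\LL^c$ times the class of an effective object. By continuity, the object and the equality extend to a nonempty open subset of $S$. We push the equality forward with compact support, and apply noetherian induction to the complement.
\end{proof}

\begin{lemma}\label{CW}
Give the coordinates of $\Aff^N_k$ nonnegative rational weights $w_a$. Let $Z$ be the zero locus of weighted homogeneous polynomials, possibly zero, of degrees $\epsilon_l\geq0$. If $\sum w_a>\sum\epsilon_l$, then $[Z]$ is divisible by $\LL$.
\end{lemma}

\begin{proof}
By Lemma \ref{fiber} we may treat the variables of weight zero as constants. We may then assume that the weights and degrees are positive integers. Replace each variable $x_a$ by a product of $w_a$ new variables. Over each coordinate stratum of $\Aff^N$ this is a trivial fibration, and the class of its fiber is $(-1)^{\sum(w_a-1)}$ modulo $\LL$. So we may assume that all weights are one. Then $[Z]=1+(\LL-1)[\bar Z]$ with $\bar Z\subseteq\PP^{N-1}$, and we need to prove $[\bar Z]\equiv1$ modulo $\LL$.

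We argue as in \cite{FR}. Let $\pi:{\mathcal Z}\to S$ be the universal projective zero locus over the affine space of all tuples of forms of the given degrees. The variety $\mathcal Z$ is a vector bundle over $\PP^{N-1}$, so it is smooth. The generic fiber of $\pi$ is a point or a smooth Fano variety. Its zero-cycles of degree zero are therefore torsion over any field extension.

Endomorphisms of $\pi_*\QQ$ in $DM_c(S)$ are given by cycles on ${\mathcal Z}\times_S{\mathcal Z}$, with the usual composition of correspondences \cite{Jin}. A normalized power of the hyperplane class on the first factor gives a projector onto $\QQ_S$, so that $\pi_*\QQ=\QQ_S\oplus M$. Over the generic point of the second factor, the projector onto $M$ is a zero-cycle of degree zero. Hence this projector is supported on ${\mathcal Z}\times_S E$ for a divisor $E\subset{\mathcal Z}$. It lifts to ${\mathcal Z}\times_S\widetilde E$, where $p:\widetilde E\to S$ is a resolution of $E$. Thus it factors through the Gysin map $p_*\QQ(-1)[-2]\to\pi_*\QQ$, and $M$ is a direct summand of $p_*\QQ(-1)[-2]$. Pullback to the point of $S$ which defines $\bar Z$ finishes the proof.
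\end{proof}

For a polynomial $F$ in $r$ variables put
$$
\Theta(F)=\LL\,[\{F=0\}]-\LL^r.
$$
A \emph{weight system} for $F$ is a vector $q\in([0,1]\cap\QQ)^r$ with respect to which $F$ is homogeneous of degree one.

\begin{lemma}\label{quadratic}
Let $c\geq1$ be an integer. Suppose that $F$ has a weight system $q$ with entries in $\{0,\frac12,1\}$ and $|q|\geq c-1$, and a weight system $q'$ with $|q'|>c-1$. Then $\Theta(F)$ is divisible by $\LL^c$.
\end{lemma}

\begin{proof}
Denote the variables of $q$-weight $0$, $\frac12$ and $1$ by $z$, by $x_1,\ldots,x_p$ and by $v_1,\ldots,v_h$ respectively. Then $|q|=h+\frac p2$ and
$$
F=Q_z(x)+\sum_a v_ag_a(z),
$$
where $Q_z$ is a quadratic form.

Let us calculate $\Theta$ for fixed $z$. It is zero unless $z$ lies in the common zero locus $Z_0$ of the $g_a$. Let $z\in Z_0$ and let $\rho$ be the rank of $Q_z$. The rational motive of a smooth quadric is a sum of Tate motives and, in even dimension, a twist of the character of its discriminant. It follows that $\Theta$ is zero for odd $\rho$, and for even $\rho$ it equals
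$$
(\LL-1)\,\LL^{h+p-\rho/2}\,\chi,\qquad \chi=[\{w^2=\Delta\}]-1,
$$
where $\Delta$ is the signed discriminant of the nondegenerate part of $Q_z$. The exponent of $\LL$ is an integer. It is at least $|q|$, with equality only if $\rho=p$. If $|q|>c-1$, then we are done by Lemma \ref{fiber}.

Suppose that $|q|=c-1$. Then $p$ is even, and Lemma \ref{fiber} gives
$$
\Theta(F)\equiv(\LL-1)\,\LL^{c-1}([Z_1]-[Z_0])\pmod{\LL^c},
$$
where $Z_1\subseteq Z_0\times\Aff^1$ is given by $w^2=(-1)^{p/2}\det Q_z$. The determinant is $q'$-homogeneous of degree $\epsilon=p-2\sum q'(x_a)$. If $\epsilon<0$, then it vanishes and $[Z_1]=[Z_0]$. Otherwise we give $w$ the weight $\epsilon/2$. For $Z_1$, the sum of the weights minus the sum of the degrees is
$$
\sum q'(z_a)-\frac\epsilon2-\sum(1-q'(v_a))=|q'|-|q|>0.
$$
For $Z_0$ this difference is at least as large. By Lemma \ref{CW}, both classes are divisible by $\LL$.
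\end{proof}

We return to the notation of Section \ref{intro}, and assume that $D$ has no zero rows.

\begin{definition}\label{cert}
A vector $u\in\QQ_{\geq0}^I$ is \emph{admissible} if $u\cdot d_j\leq1$ for all $j$. A \emph{certificate} for an integer $c\geq1$ is a pair of admissible vectors $u,u'$ such that $2u$ is integral, $u\cdot e\geq c-1$ and $u'\cdot e>c-1$.
\end{definition}

\begin{proposition}\label{AK}
Suppose that there is a certificate for $c$. Let $f_j$ be arbitrary forms of multidegrees $d_j$ over $k$. Then the class of $U=P\setminus\bigcup_j\{f_j=0\}$ is divisible by $\LL^c$.
\end{proposition}

\begin{proof}
For $J'\subseteq J$ let $Z_{J'}\subseteq\prod_i\Aff^{n_i+1}$ be the zero locus of the $f_j$ with $j\in J'$. By inclusion and exclusion,
$$
(\LL-1)^{|I|}[U]=\sum_{J'\subseteq J}(-1)^{|J'|}[Z_{J'}].
$$
Put $F=\sum_{j\in J'}y_jf_j$. Projection along the variables $y_j$ gives
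$$
\Theta(F)=\LL^{|J'|}(\LL-1)[Z_{J'}].
$$
An admissible $u$ defines a weight system for $F$, in which the coordinates of the $i$-th factor have weight $u_i$ and $y_j$ has weight $1-u\cdot d_j$. The sum of these weights is at least $|J'|+u\cdot e$. By Lemma \ref{quadratic}, $\Theta(F)$ is divisible by $\LL^{|J'|+c}$. So each $[Z_{J'}]$ is divisible by $\LL^c$.
\end{proof}

\section{Critical covering problems}\label{covering}
In this section $D$ is a nonnegative integer matrix without zero rows or columns, $e$ is any vector of positive integers, and $\tau$ is defined by \eqref{tau}. We refer to the rows as \emph{blocks} and to the columns as \emph{equations}.

The \emph{incidence graph} $\Gamma$ has vertex set $I\sqcup J$, with $d_{ij}$ edges between $i$ and $j$. We denote its first Betti number by $b$. The degree of an equation is $|d_j|$. To restrict the problem to a set of blocks, we keep these rows and discard the columns which become zero. The number $\tau$ is additive over the connected components of $\Gamma$. A connected problem is called \emph{linear} if it has one block and all its equations have degree one.

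We call $e$ \emph{critical} if $\tau$ drops whenever an entry of $e$ is decreased. We call it \emph{weakly critical} if $\tau$ drops whenever an entry is replaced by zero.

It is useful to think of the block $i$ as a set of $e_i$ \emph{units}. A set of units is \emph{covered} by the equation $j$ if it has at most $d_{ij}$ elements in the block $i$ for all $i$. Then $\tau(e)$ is the least number of parts in a partition of all units into covered sets. Let $G$ be the graph on the units whose edges are the covered pairs. It is connected if the problem is connected and not linear.

We include a proof of the following form of the theorem of \cite{Gal,Ste,Seb}.

\begin{lemma}\label{gallai}
Let the problem be connected, not linear, and critical. Then every unit is the only singleton of some minimum partition. In particular, $|e|\geq2\tau(e)-1$. If equality holds, then $G$ minus any one unit has a perfect matching.
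\end{lemma}

\begin{proof}
Criticality means that every unit is a singleton of some minimum partition. Two singletons of a minimum partition are never adjacent in $G$.

Let $\mathcal P$ be a minimum partition with a singleton $s$, and let $t$ be adjacent to $s$. We claim that there is a minimum partition in which $t$ is a singleton and all other singletons are singletons of $\mathcal P$. Take a minimum partition $\mathcal Q$ which contains $\{t\}$. By minimality, any $r$ parts of $\mathcal Q$ meet at least $r$ parts of $\mathcal P$. Hall's theorem gives a bijection $\phi:{\mathcal Q}\to{\mathcal P}$ with $Q\cap\phi(Q)\neq\emptyset$. Let ${\mathcal Q}_0\subseteq{\mathcal Q}$ be the smallest family which contains $\{t\}$ and, along with each $Q$, all the parts that meet $\phi(Q)$. Let $E_0$ be the union of the $\phi(Q)$ for $Q\in{\mathcal Q}_0$. In $\mathcal P$ we replace these $\phi(Q)$ by the sets $Q\cap E_0$. Each $Q\neq\{t\}$ in ${\mathcal Q}_0$ meets both $\phi(Q)$ and $\phi(Q')$ for some other $Q'\in{\mathcal Q}_0$. So $t$ is the only new singleton, which proves the claim.

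Now start with a minimum partition that has the least positive number of singletons. By the claim, we can move one singleton along any path in $G$ while the others stay in place. Since $G$ is connected, there can be no others.
\end{proof}

\begin{lemma}\label{unicyclic}
Let the problem be connected with $b\leq1$. Then there is an admissible $u$ with $2u$ integral and $u\cdot e\geq\tau(e)-\frac12$. If moreover $e$ is weakly critical, then all equations have degree at most two, and for $b=0$ the problem is linear.
\end{lemma}

\begin{proof}
A minor of $D$ is a signed count of the perfect matchings of a subgraph of $\Gamma$. Hence the minors have absolute value at most two, and at most one if $\Gamma$ is a forest. Let $\nu$ be the minimum in \eqref{tau} taken over real $c\geq0$. By linear programming duality, $\nu$ is the maximum of $u\cdot e$ over admissible $u$. By Cramer's rule, both optima are attained at half-integral vectors, and at integral ones in the case of a forest. So $\tau(e)=\nu$ if $b=0$.

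Let $b=1$ and let $j$ be an equation on the cycle. Take a half-integral optimal $c$, round $c_j$ up and fix it. The problem for the remaining variables is given by a forest, so it has an integral optimum. Thus $\tau(e)\leq\nu+\frac12$.

If $u_i=0$, then $u$ shows that $\tau$ does not drop when $e_i$ is replaced by zero. So in the weakly critical case all $u_i$ are at least $\frac12$, and for $b=0$ they can be taken to be $1$. This gives the last claim.
\end{proof}

The main result of this section is the following.

\begin{proposition}\label{key}
Let the problem be connected and weakly critical, and suppose that $|e|+b-1\leq2\tau(e)$. Then there is a certificate for $\tau(e)$.
\end{proposition}

\begin{proof}
Write $\tau=\tau(e)$. For $b\leq1$ we take $u'=u$ from Lemma \ref{unicyclic}. Let $b\geq2$. A minimal vector $e'\leq e$ with $\tau(e')=\tau$ is positive and critical. Lemma \ref{gallai} gives
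$$
2\tau-1\leq|e'|\leq|e|\leq2\tau+1-b.
$$
Therefore $b=2$, the vector $e$ is critical, $|e|=2\tau-1$, and $G$ minus any unit has a perfect matching. If all equations have degree at most two, we take $u=u'=(\frac12,\ldots,\frac12)$. So we assume that some equation $j_0$ has degree at least three.

\smallskip
\emph{Step 1. A decomposition of the blocks.}
Put $T_i=\min(d_{ij_0},e_i)$. Then $\tau(e-T)=\tau-1$. Choose a minimal nonnegative $e''\leq e-T$ with $\tau(e'')=\tau-1$. Let $I_0$ be the set of blocks where $e''$ vanishes, and let $W$ be the set of units of $G$ in these blocks. We call the connected components of the problem restricted to $I\setminus I_0$ \emph{pieces}. On each piece $K$ the vector $e''_K$ is critical, and the covering numbers $\tau(e''_K)$ add up to $\tau-1$. We call a nonlinear piece odd or even according to the parity of $|e_K|$.

The set $I_0$ is nonempty. Otherwise $T=d_{j_0}$ and $|e''|\leq2\tau-4$, in contradiction with Lemma \ref{gallai}.

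The components of $G\setminus W$ are the nonlinear pieces and the individual units of the linear pieces. Let $o$ be the number of components of odd size. A matching which misses only one unit, chosen in $W$, shows that $o\leq|W|-1$. On the other hand, $\tau(e_K'')=|e''_K|\leq|e_K|$ for linear pieces. For nonlinear pieces Lemma \ref{gallai} gives
$$
\tau(e''_K)\leq\lceil|e''_K|/2\rceil\leq\lceil|e_K|/2\rceil.
$$
Adding these up, we get
$$
\tau-1\leq\tfrac12(|e|-|W|+o)\leq\tau-1.
$$
So equality holds throughout, and $o=|W|-1$. Also, $e''=e$ on linear and odd pieces, and $|e_K-e''_K|\leq1$ on even pieces. An equation is adjacent to at most one piece, and $T_i=d_{ij_0}$ outside $I_0$. It follows that all edges at $j_0$ go to $I_0$, except possibly for one edge which goes to an even piece.

\smallskip
\emph{Step 2. Counting cycles.}
Let $\Gamma_0\subseteq\Gamma$ consist of $I_0$, the linear and odd pieces, and the equations adjacent to these pieces, with all their edges. We claim that $\Gamma_0$ is connected. Each of its components meets $I_0$, because $\Gamma$ is connected. Suppose that a component has $w'$ units of $W$ and $o'$ of the odd components of $G\setminus W$. A matching which misses only one of these $w'$ units gives $o'\leq w'-1$. Since $o=|W|-1$, the claim follows.

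Contract $\Gamma_0$ to a point. The equation $j_0$ is joined to this point by at least two edges. Each even piece contains a cycle by Lemma \ref{unicyclic}. Since $b=2$, the equation $j_0$ has degree exactly three, and one of the following holds.
\begin{itemize}
\item All three edges at $j_0$ go to $I_0$, and there are no even pieces.
\item Two edges go to $I_0$ and the third goes to the only even piece $K$, whose first Betti number is one.
\end{itemize}
In both cases we have already found two independent cycles. So $\Gamma_0$ is a tree, and by Lemma \ref{unicyclic} there are no odd pieces. Moreover, any equation other than $j_0$ outside $\Gamma_0$ either has degree one or has all its edges going to $K$. In the latter case its degree is at most two, again by Lemma \ref{unicyclic}.

\smallskip
\emph{Step 3. The equations of $\Gamma_0$ have degree at most two.}
Such an equation $j$ has exactly one edge to a linear piece. Suppose that it also has edges to blocks $i,i'\in I_0$. These are distinct, as $\Gamma_0$ is a tree. Let $\Gamma'$ be the component of $\Gamma_0\setminus j$ which contains $i'$. A matching that misses only a unit of $i'$ shows that $\Gamma'$ has more units of $W$ than units of linear pieces.

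Now take a matching that misses only a unit $t$ of the block $i$. Since $o=|W|-1$, it pairs $W\setminus t$ with the units of the linear pieces. So some unit of $W$ in $\Gamma'$ is paired with a unit of a linear piece outside $\Gamma'$. This pair must be covered by $j$, and its first unit must lie in the block $i'$. Then $j$ covers the pair together with $t$. We obtain a partition into $\tau-1$ covered sets, which is impossible.

\smallskip
\emph{Step 4. The certificate.}
Let $u$ be $0$ on $I_0$, $1$ on the linear pieces, and $\frac12$ on $K$ if it is present. This vector is admissible and $u\cdot d_{j_0}\leq\frac12$. The linear pieces have $|W|-1$ units in total, so $u\cdot e=\frac12(|e|-1)=\tau-1$. Let $u'$ be the average of $u$ and $(\frac12,\ldots,\frac12)$. It is admissible, because $j_0$ has degree three and all other equations have degree at most two. Finally, $u'\cdot e=\tau-\frac34$.
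\end{proof}

\begin{remark}
The last case of the proof includes the cubic surface. It also includes the fourfold of multidegrees $(2,1,0)$, $(0,1,1)$, $(1,0,1)$ in $\PP^3\times\PP^2\times\PP^2$, and its analogs built on longer odd cycles. This is the reason for allowing two different vectors in Definition \ref{cert}.
\end{remark}

\section{Complete intersections in products of projective spaces}\label{ci}
We use the notation of Section \ref{intro}, with general $H_j$. For $I'\subseteq I$ we put $P_{I'}=\prod_{i\in I'}\PP^{n_i}$. If the rows of $D$ indexed by $I'$ are nonzero, let $\tau_{I'}$ be the minimum in \eqref{tau} when only the inequalities with $i\in I'$ are imposed.

\begin{lemma}\label{bott}
Let $Y$ be a smooth projective variety. Let $H'_j$ be smooth divisors on $Y\times P_{I'}$ which meet transversally and have degrees $d_{ij}$ along the factors $\PP^{n_i}$, $i\in I'$. Assume that none of these rows of degrees is zero. Then the cohomology with compact support of the complement of $H'=\sum H'_j$ has weights at least $2\tau_{I'}$.
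\end{lemma}

\begin{proof}
The $p$-th graded piece of the Hodge filtration is the cohomology of $\Omega^p(\log H')(-H')$. By Hodge symmetry it suffices to show that it vanishes for $p<\tau_{I'}$.

Let $\mathcal A$ be the extension of $\bigoplus_j{\mathcal O}$ by $\Omega^1$ given by the Atiyah classes of the ${\mathcal O}(H'_j)$. By transversality, the first jets of the equations give an exact sequence of vector bundles
$$
0\to\bigoplus_j{\mathcal O}(-H'_j)\to{\mathcal A}\to\Omega^1(\log H')\to0.
$$
Its $p$-th exterior power gives a resolution of $\Omega^p(\log H')(-H')$. The terms of this resolution are filtered by the bundles $\Omega^r(-\sum_j(1+c_j)H'_j)$ with $r+|c|\leq p$.

By Bott's formula, for $l>0$ the bundle $\Omega^{r_i}(-l)$ on $\PP^{n_i}$ is acyclic unless $l+r_i\geq n_i+1$. By the K\"unneth formula, nonzero cohomology therefore requires $(Dc)_i+r_i\geq e_i$ for all $i\in I'$, where $r_i\geq0$ and $\sum r_i\leq r$. This implies $\tau_{I'}\leq|c|+r\leq p$.
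\end{proof}

The next statement says that an overdetermined subsystem leaves no room for new cohomology.

\begin{proposition}\label{over}
Let $I=I_0\sqcup I_1\sqcup I_2$ and $J=J_1\sqcup J_2$. Suppose that the equations in $J_1$ involve only $I_0\cup I_1$, those in $J_2$ involve only $I_0\cup I_2$, and $D$ has no zero rows. If
$$
n':=\sum_{i\in I_0\cup I_1}n_i-|J_1|<2\tau_{I_1},
$$
then the restriction map $\bigoplus_{j\in J_1}H^*(X_{J\setminus j})\to H^*(X)$ is surjective. In particular, $V=0$.
\end{proposition}

\begin{proof}
For $J'\subseteq J_1$ let $X'_{J'}\subseteq P_{I_0\cup I_1}$ be the smooth variety given by the equations in $J'$. Let $A_{J'}$ be the derived direct image of its constant sheaf on $P_{I_0}$. The variety $X_{J'\cup J_2}$ is the fiber product over $P_{I_0}$ of $X'_{J'}$ and a fixed subvariety of $P_{I_0\cup I_2}$. By the relative K\"unneth formula, it suffices to show that the restriction morphism
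$$
\rho:\bigoplus_{j\in J_1}A_{J_1\setminus j}\to A_{J_1}
$$
has a section. By the decomposition theorem \cite{BBD}, both sides are direct sums of shifts of semisimple perverse sheaves. So it suffices to show that the cokernel $Q^l$ of $\pH^l(\rho)$ is zero for all $l$.

Suppose otherwise. Multiplication by an ample class of $P_{I_0\cup I_1}$ commutes with $\rho$. By the relative hard Lefschetz theorem for $X'_{J_1}$, it induces surjections $Q^{n'-r}\to Q^{n'+r}$ for $r\geq 0$. Hence $Q^l\neq0$ for some $l\leq n'$.

Let $s$ be the dimension of the support of $Q^l$, and let $Y\subseteq P_{I_0}$ be the intersection of $s$ general very ample divisors. We restrict all complexes to $Y$. By transversality, this shifts their perverse degrees by $s$. So for $a=l-s\leq n'$ the cokernel $Q$ of $\pH^a(\rho|_Y)$ is nonzero and has finite support.

Let $Y'\to Y$ be a double cover branched along a general very ample divisor $Z$, which misses this support. If $Y$ is finite, we take the trivial double cover. Let $\mathcal L$ be the corresponding rank one local system on $Y\setminus Z$. By Bertini's theorem, the equations in $J_1$ define smooth transversal divisors on $Y'\times P_{I_1}$. Denote their intersections by $X''_{J'}$. The anti-invariant part of $H^a(X''_{J'})$ is $H^a_c(Y\setminus Z,A_{J'}\otimes{\mathcal L})$.

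Since $Y\setminus Z$ is affine, its perverse sheaves have no cohomology with compact support in negative degrees. Hence for a complex $A$ on $Y$ there is a natural map
$$
H^a_c(Y\setminus Z,A\otimes{\mathcal L})\to H^0_c(Y\setminus Z,\pH^a(A)\otimes{\mathcal L}).
$$
It is surjective if $A$ is the sum of its shifted perverse cohomology sheaves. We obtain a surjection from $H^a(X''_{J_1})$ onto the nonzero space $H^0_c(Y\setminus Z,Q\otimes{\mathcal L})$, which vanishes on the image of $\rho$. Thus the map
$$
\bigoplus_{j\in J_1}H^a(X''_{J_1\setminus j})\to H^a(X''_{J_1})
$$
has a nonzero cokernel. This cokernel is the weight $a$ part of $H_c^{a+|J_1|}$ of the complement of the divisors in $Y'\times P_{I_1}$. Since $a\leq n'<2\tau_{I_1}$, we get a contradiction with Lemma \ref{bott}.

The space $V$ is orthogonal to the image of the restriction map, so it is zero.
\end{proof}

\begin{theorem}\label{main}
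For any $(n_i)$ and $D$, and for very general $H_j$, all Hodge classes on $X$ are algebraic.
\end{theorem}

\begin{proof}
We use induction on $|I|+|J|$. A zero row of $D$ splits off a projective space as a factor of $X$, so we may assume that there are none. Then $H$ is ample, and Section \ref{flat} applies with $B=0$. By induction, the Hodge conjecture holds for $X_{J'}$ for all proper subsets $J'\subset J$. We may assume that $n>0$. By Lemma \ref{reduce} and its proof, it remains to treat the degree $n=2t$ in the case when $V$ contains a nonzero Hodge class.

The space $S_c$ consists of the polynomials of multidegree $Dc-e$. If $Dc\geq e$, then the multiplication maps of Proposition \ref{NL} are surjective. That proposition therefore gives $\tau_I\geq t$.

Choose a minimal subset $I'\subseteq I$ with $\tau_{I'}=\tau_I$, and put $I_0=I\setminus I'$. Then $e_i>0$ for $i\in I'$. Let $C$ run over the connected components of the covering problem restricted to $I'$. Each of them is weakly critical, and $\sum_C\tau_C=\tau_I$. Let $J_C$ be the set of equations of $C$ and let $b_C$ be its first Betti number. Counting the vertices and edges of the incidence graph, we find
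$$
n_C:=\sum_{i\in C}n_i-|J_C|=|e_C|+b_C-1.
$$

We claim that $n_C\leq2\tau_C$ for all $C$. Otherwise, let $I_2$ be the union of the components for which this fails, and let $J_2$ be the union of their $J_C$. Put $I_1=I'\setminus I_2$ and $J_1=J\setminus J_2$. Then
$$
n'=n-\sum_{C\subseteq I_2}n_C<2t-2\tau_{I_2}\leq2\tau_{I_1}.
$$
Proposition \ref{over} gives $V=0$, contrary to our assumption.

By Proposition \ref{key}, each component $C$ now has a certificate for $\tau_C$. Project $U=P\setminus H$ to $P_{I_0}$. The fiber over any point is either empty, or is the product over $C$ of the complements in $P_C$ of the hypersurfaces indexed by $J_C$. By Proposition \ref{AK} its class is divisible by $\LL^{\tau_I}$. By Lemma \ref{fiber} the same is true for $[U]$. Now \eqref{delta} and the induction hypothesis give
$$
0=\delta_t([U])=\sum_{J'\subseteq J}(-1)^{|J'|}\delta_t([X_{J'}])=(-1)^{|J|}\delta_t([X]).
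$$
This finishes the proof.
\end{proof}

\begin{corollary}
Suppose that $D$ has no zero rows, $X$ is very general and $V\neq0$. Then $V$ contains a nonzero Hodge class if and only if $n=2\tau(e)$. In this case $V$ is spanned by algebraic classes.
\end{corollary}

\begin{proof}
The space $V$ is isomorphic to the weight $n$ part of $H_c^{n+|J|}(U)$. By Lemma \ref{bott} and its proof, it has only Hodge types $(p,q)$ with $p,q\geq\tau(e)$. So $n\geq2\tau(e)$, and in the case of equality $V$ consists of Hodge classes. It remains to apply Proposition \ref{NL} and Theorem \ref{main}.
\end{proof}

\section{Mirror families}\label{mir}
Let $E_i$ be a set of $n_i+1$ elements. Let $T_i\subset(\CC^*)^{E_i}$ be the torus given by $\prod_{a\in E_i}z_a=1$, and put $T=\prod_{i\in I}T_i$. If $e=0$, then $\bigsqcup_iE_i$ has a partition into sets $E^j$, $j\in J$, with $|E_i\cap E^j|=d_{ij}$. The Batyrev-Borisov mirror of $X$ is birational to
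$$
Y_I=\{g_j=0,\ j\in J\}\subseteq T,\qquad g_j=c_{0j}+\sum_{a\in E^j}c_az_a.
$$
Let $\nabla_j$ be the Newton polytope of $g_j$. By a smooth toric compactification of $Y_I$ we mean its closure $\bar Y_I$ in a smooth projective toric variety $\bar T$ whose fan refines the normal fans of all $\nabla_j$.

\begin{theorem}\label{mirror}
For very general coefficients, all Hodge classes on $\bar Y_I$ are algebraic.
\end{theorem}

\begin{proof}
Call $\xi\in R(\CC)$ \emph{good} if $\delta_t(\xi)=0$ for all $t$. Good classes form a $\ZZ[\LL]$-module. If $(\LL-1)\xi$ is good, then so is $\xi$, by induction on $t$. For $I'\subseteq I$ we define $Y_{I'}$ by deleting the variables of the other blocks and the equations which become constant. We will prove the theorem, together with the statement that $[Y_I]$ is good, by induction on $|I|$.

We apply Section \ref{flat} to $\bar T$, its toric boundary $B$ and the closures $H_j$ of $\{g_j=0\}$. The bundle $\Omega^p(\log B)(-B)$ is a sum of copies of the canonical bundle, and $H$ is nef and big. So the assumptions of Section \ref{flat} hold by the Kawamata-Viehweg vanishing theorem.

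We first show that all toric strata of the varieties $\bigcap_{j\in J'}H_j$, other than $Y_I$ itself, have good classes. Up to a torus factor, such a stratum is given in $T$ by the initial forms of the $g_j$, $j\in J'$, with respect to a weight $w$ such that $\sum_{a\in E_i}w_a=0$ for all $i$. Call a block \emph{complete} if all its variables occur in these equations. Variables of the initial forms have $w_a\leq0$, so $w$ vanishes on complete blocks. Hence every equation which involves a complete block has a constant term. Moreover, some block is incomplete unless $w=0$ and $J'=J$.

Take an incomplete block $i$ and a variable of it which does not occur. The remaining variables of this block are coordinates on $T_i$, and we eliminate them one at a time. A coordinate which does not occur contributes a factor $\LL-1$. If a coordinate $z$ occurs, then it does so in a single equation $cz+r=0$. The class of the system is then the class of the system without this equation, minus the class of the system with the equation $r=0$, both taken in the torus without $z$. These steps may make further blocks incomplete, but they preserve the property of the constant terms. Continuing in this way, we write the class as a $\ZZ[\LL]$-combination of the $[Y_{I'}]$ with $I'\neq I$. It is good by induction.

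In particular, the Hodge conjecture holds for all $\bigcap_{l\neq j}H_l$ and $\bar Y_I\cap B_k$, and $[\bar Y_I]-[Y_I]$ is good. The case $n\leq0$ is trivial. For $n>0$, by Lemma \ref{reduce} it remains to check the condition of Proposition \ref{NL} for $c=0$.

The space $S_{c}$ is spanned by the characters in the interior of the polytope $\sum_j(1+c_j)\nabla_j$. In particular, $1\in S_0$. Write a real character $\mu$ of $T$ as $\prod z_a^{\mu_a}$, where $\min_{a\in E_i}\mu_a=0$ for all $i$, and put $\varphi_j(\mu)=\sum_{a\in E^j}\mu_a$. The function $\varphi_j$ is convex and positively homogeneous. It is at most one on $\nabla_j$ and vanishes on the other $\nabla_l$. Hence an interior lattice point $\mu$ of $\sum_j(1+c_j)\nabla_j$ satisfies $\varphi_j(\mu)\leq c_j$. Such a character is a product of monomials, with $c_j$ of them taken from $g_j$ for each $j$. This is the required surjectivity.
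\end{proof}

\begin{remark}
The projective orbifold models of the mirror are dominated by the varieties $\bar Y_I$. Pulling back and pushing forward shows that their Hodge classes are algebraic as well.
\end{remark}

\section{Concluding remarks and open questions}\label{last}
The natural next step is to treat all pairs of dual reflexive Gorenstein cones. Sections \ref{flat} and \ref{motivic} depend little on the ambient space, but Section \ref{covering} uses the product structure in an essential way. For a general cone, faces which are simplices contribute pieces of the cohomology of Fermat varieties, and certificates should not be expected to exist. Is there a structure theorem for the lattice polytopes whose summand of stringy cohomology consists of Hodge classes?

Our proof does not exhibit the cycles. It would be interesting to construct sheaves or matrix factorizations which represent them, perhaps starting from a certificate. These would be natural objects of the categories of boundary conditions discussed in \cite{Bor}, and one can ask for their Lagrangian mirrors.

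Finally, Lemma \ref{bott} suggests that $[P\setminus H]$ is divisible by $\LL^{\tau(e)}$ for all multidegrees. This would be a form of the generalized Hodge conjecture for complete intersections. Theorem \ref{main} was within reach because it needs this statement only for critical systems with at most two independent cycles.

\end{document}
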